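\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}

\newcommand{\sz}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Feasible densities for restricted completion of partial Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a pair $(\alpha,\beta)$ feasible if, for all large $n$, every $\alpha$-dense partial Latin square of order $n$ that avoids a given $(\beta n,\beta n,\beta n)$-array has a completion which still avoids it. Andr\'en, Casselgren and Markstr\"om showed that $(10^{-5},10^{-5})$ is feasible, and asked whether the feasible pairs form a convex set. We prove that $(\alpha,\beta)$ is feasible whenever $4\alpha+3\beta<1$ and $2\alpha+4\beta<1$. This is best possible at each of the corners $(1/4,0)$, $(1/10,1/5)$ and $(0,1/4)$ of this region, and at infinitely many other points. We also prove that the set of feasible pairs is not convex.
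\end{abstract}

\section{Introduction}

An \emph{array of order $n$} is an $n\times n$ table $A$ with a set $A(i,j)\subseteq\{1,\dots,n\}$ of symbols in each cell. It is an \emph{$(m,m,m)$-array} if every cell holds at most $m$ symbols and no symbol occurs more than $m$ times in one row or one column. A \emph{partial Latin square} (PLS) is a $(1,1,1)$-array, and it is \emph{$\alpha$-dense} if every row, column and symbol is used at most $\alpha n$ times. A \emph{completion} of a PLS $P$ is a Latin square of the same order containing all entries of $P$. We say that $P$ \emph{avoids} $A$ if $P(i,j)\cap A(i,j)=\emptyset$ for all $i,j$.

Daykin and H\"aggkvist \cite{DH} conjectured that every $\frac14$-dense PLS has a completion, and Wanless \cite{Wanless} showed that no larger constant is possible. Bartlett \cite{Bartlett} obtained a constant close to $10^{-4}$. For large orders, Barber et al.\ \cite{BKLOT} reduced the problem to its fractional relaxation. This has led to all constants below $1/25$ \cite{BD}, to $2/25$ \cite{YF}, to all constants below $1/5$ \cite{HC}, and to the constant $0.231$ of Allsop et al.\ \cite{ABLP}. The last result builds on the proof of Nash-Williams' conjecture by Delcourt and Postle \cite{DP}.

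The study of avoidable arrays goes back to H\"aggkvist \cite{Haggkvist}, who suggested that every $(\beta n,\beta n,\beta n)$-array with $\beta\le\frac13$ is avoided by some Latin square. An example of Pebody (see \cite{CO}) rules out larger values. Andr\'en et al.\ \cite{ACO} completed the proof that some $\beta>0$ suffices. For the analogous problem on Steiner triple systems, Lee \cite{Lee} found a parity obstruction at $\frac14$, and Delcourt, Lesgourgues and Postle \cite{DLP} showed that this is the right constant; see also \cite{Exact}. The paper \cite{DLP} also treats missing edges and forbidden triangles simultaneously. It gives fractional decompositions, in the non-partite setting, when $\alpha/0.21+\beta/0.27\le1$.

Andr\'en, Casselgren and Markstr\"om \cite{ACM} combined the two problems on Latin squares. Let us call a point $(\alpha,\beta)$ with $\alpha,\beta\ge0$ \emph{feasible} if the following holds for all sufficiently large $n$: whenever an $\alpha$-dense PLS $P$ of order $n$ avoids a $(\beta n,\beta n,\beta n)$-array $A$, some completion of $P$ avoids $A$. The main theorem of \cite{ACM} is proved by showing that $(10^{-5},10^{-5})$ is feasible, and we know of no later improvement with both parameters positive. Our main result is the following.

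\begin{theorem}\label{th:main}
If $4\alpha+3\beta<1$ and $2\alpha+4\beta<1$, then $(\alpha,\beta)$ is feasible.
\end{theorem}

In particular it suffices that $\alpha+\beta<\frac14$, or that $\alpha,\beta<\frac17$. The case $\beta=0$ is the asymptotic form of the Daykin--H\"aggkvist conjecture.

To describe how sharp Theorem \ref{th:main} is, call $(\alpha,\beta)$ \emph{tight} if $(\alpha+\eta,\beta+\eta)$ is infeasible for every $\eta>0$.

\begin{theorem}\label{th:tight}
\begin{enumerate}
\item[(i)] The points $(\frac14,0)$, $(\frac18,\frac16)$ and $(\frac1{10},\frac15)$ of the line $4\alpha+3\beta=1$ are tight.
\item[(ii)] A point of the line $2\alpha+4\beta=1$ with $0\le\alpha\le\frac1{10}$ is tight if and only if $\alpha=0$ or $1/\alpha$ is an integer.
\end{enumerate}
\end{theorem}

So neither inequality in Theorem \ref{th:main} can be relaxed. It is asked in \cite{ACM} whether the feasible points form a convex set. With feasibility understood for large orders, as above, the answer is no.

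\begin{corollary}\label{cor:convex}
The set of feasible points is not convex.
\end{corollary}

Section 2 restates Theorem \ref{th:main} in terms of tripartite graphs and outlines the proof, which occupies Section 3. Theorem \ref{th:tight} and Corollary \ref{cor:convex} are proved in Section 4. Section 5 discusses what remains open.

\section{Terminology, notation and outline of the proof of Theorem \ref{th:main}}

A \emph{complex} of order $n$ is a tripartite graph $G$, with parts $X,Y,Z$ of size $n$, in which every triangle is declared either \emph{allowed} or \emph{forbidden}. It is an \emph{$(\alpha,\beta)$-complex} if every vertex has at most $\alpha n$ non-neighbours in each of the other two parts, and every edge lies in at most $\beta n$ forbidden triangles. We write $N(v)$ for the set of neighbours of $v$, and $M(v)$ for the set of its non-neighbours in the other two parts.

We orient the edges from $X$ to $Y$, from $Y$ to $Z$ and from $Z$ to $X$. The \emph{imbalance} of a vertex is the absolute difference between its outdegree and its indegree. A graph is \emph{divisible} if all imbalances are zero. A \emph{decomposition} of a subgraph of $G$ is a partition of its edges into allowed triangles. A \emph{fractional decomposition} is a non-negative weighting of the allowed triangles which gives every edge total weight $1$.

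A vector in $\ZZ^{E(G)}$ is \emph{balanced} if at every vertex its sums over the incoming and the outgoing edges agree. We identify subgraphs with their characteristic vectors. The complex is \emph{obstructed} if some balanced vector is not an integer combination of allowed triangles.

We use Farkas' lemma, the Karush--Kuhn--Tucker conditions, the theorems of Hall and K\H{o}nig, and the Chernoff--Hoeffding bounds. We also need a special case of a theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ}, and a theorem of Erd\H{o}s \cite{Erdos}.

\begin{theorem}\label{th:egj}
There is $c>0$ such that the following holds for large $\Delta$. Let $\mathcal H$ be a $3$-uniform hypergraph with maximum degree at most $\Delta$ and at most $\exp(\Delta^{c^2})$ edges, in which any two vertices lie in at most one edge. Let $E_1,\dots,E_N$ be sets of at least $\Delta^{1/2}$ edges each, where $N\le\exp(\Delta^{c^2})$. Then $\mathcal H$ has a matching containing $(1\pm\Delta^{-c})|E_i|/\Delta$ edges of $E_i$ for every $i$.
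\end{theorem}

\begin{theorem}\label{th:erdos}
Given $r$, $t$ and $c>0$, and for large $n$, every $r$-partite $r$-uniform hypergraph with parts of size $n$ and at least $cn^r$ edges contains a complete $r$-partite hypergraph with $t$ vertices in each part.
\end{theorem}

We shall prove Theorem \ref{th:main} in the following more general form.

\begin{theorem}\label{th:main2}
If $4\alpha+3\beta<1$ and $2\alpha+4\beta<1$, then every divisible $(\alpha,\beta)$-complex of sufficiently large order has a decomposition.
\end{theorem}

To deduce Theorem \ref{th:main}, let $X,Y,Z$ be the rows, columns and symbols. The entries of $P$ are edge-disjoint triangles of $K_{n,n,n}$. Let $G$ consist of the remaining edges, and forbid the triangle $xyz$ if $z\in A(x,y)$. This is a divisible $(\alpha,\beta)$-complex, and adding a decomposition of it to $P$ gives a completion that avoids $A$.

The proof of Theorem \ref{th:main2} has four steps.

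\begin{enumerate}
\item[Step I.] Show that $4\alpha+3\beta\le1$ guarantees a fractional decomposition, and deduce that approximate decompositions exist. As in \cite{DP,ABLP,HC} we work with the dual linear program, and the idea of modifying a dual solution by weights on the vertices appears in \cite{ABLP}. Here these weights come from a convex program, whose multipliers take the place of the discharging rules of \cite{DP,ABLP}.

\item[Step II.] Determine the structure of obstructed complexes, and conclude that there are none in the range of Theorem \ref{th:main2}.

\item[Step III.] Turn integer combinations of triangles into absorbers. The cancellation along octahedra used for this is in the spirit of \cite{Keevash}.

\item[Step IV.] Combine the previous steps by iterative absorption. This method is due to Barber et al.\ \cite{BKLO}, and we follow the exposition in \cite{Minimalist}.
\end{enumerate}

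\section{Proof of Theorem \ref{th:main2}}

\subsection*{Step I: Fractional and approximate decompositions}

\begin{lemma}\label{lem:ineq}
If $a,b,b',c\ge0$ and $a+c>0$, then
\[
\frac{a(a^2+b^2)}{a^3+b^3+c^3}+\frac{c(c^2+b'^2)}{a^3+b'^3+c^3}\le\frac43 .
\]
\end{lemma}

\begin{proof}
Scale so that $a^3+c^3=2$. The function $h(s)=4s^3/(1+3s^2)$ is an increasing bijection of $[0,\infty)$. Define $s$ and $t$ by $h(s)=a^3$ and $h(t)=c^3$. For $a>0$, the derivative of the first fraction with respect to $b$ has the sign of $b(4-3a^2b-b^3)$. So this fraction is largest at $b=a/s$, where it equals $2s/3$. The bound $2s/3$ also holds when $a=0$, and likewise the second fraction is at most $2t/3$. For $|u|\le1$ we have
\[
h(1+u)+h(1-u)=2+\frac{6u^4}{16-12u^2+9u^4}\ge2 .
\]
Since $h(2)>2$, we have $s<2$. Taking $u=s-1$ gives $h(2-s)\ge2-h(s)=h(t)$, and so $s+t\le2$.
\end{proof}

\begin{lemma}\label{lem:frac}
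If $4\alpha+3\beta\le1$, then every divisible $(\alpha,\beta)$-complex has a fractional decomposition.
\end{lemma}

\begin{proof}
Let $d(v)$ be the outdegree of $v$, and let $c(xy)$ be the number of allowed triangles containing the edge $xy$. We have $c(xy)\ge d(x)-(\alpha+\beta)n$ and $d(x)\ge(1-\alpha)n\ge3(\alpha+\beta)n$, and similarly for $y$. Hence
\begin{equation}\label{eq:twothirds}
c(xy)\ge\tfrac23\max\{d(x),d(y)\}.
\end{equation}
Let $f:E(G)\to\mathbb R$ have non-negative sum on every allowed triangle. By Farkas' lemma it is enough to prove that $\sum_ef(e)\ge0$.

Consider real numbers $a_v^+,a_v^-$ such that $Q_v:=a_v^++a_v^-\ge0$ for every vertex $v$, and
\[
g(xy):=f(xy)+a_x^++a_y^-\ge0
\]
for every edge directed from $x$ to $y$. The possible vectors $Q$ form a non-empty polyhedron, so we may choose these numbers to minimize $\frac34\sum_vQ_v^{4/3}$. Put $\mu_v=Q_v^{1/3}$.

The constraints are linear, so the Karush--Kuhn--Tucker conditions give multipliers $b(e)\ge0$ and $\nu_v\ge0$ with $b(e)g(e)=0$, $\nu_vQ_v=0$ and
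\[
\sum_{e\text{ leaving }v}b(e)=\sum_{e\text{ entering }v}b(e)=\mu_v-\nu_v .
\]
If $Q_v=0$, then this equation forces $\nu_v=0$. Thus for every $v$, the edges between $v$ and either of the other parts have total $b$-weight $\mu_v$.

If $b(xy)>0$ and $xyz$ is allowed, then $g(xy)=0$, and therefore
\[
g(xz)+g(yz)\ge\mu_x^3+\mu_y^3+\mu_z^3 .
\]
Multiply this inequality by $\frac34b(xy)(\mu_x^2+\mu_y^2)/(\mu_x^3+\mu_y^3+\mu_z^3)$. Sum over all edges $xy$ with $b(xy)>0$, between any two parts, and over all such $z$.

For a fixed edge $xz$, the term $g(xz)$ arises only from edges joining $x$ or $z$ to the third part. These have total $b$-weights $\mu_x$ and $\mu_z$, respectively. By Lemma \ref{lem:ineq} with $a=\mu_x$ and $c=\mu_z$, the coefficient of $g(xz)$ is at most $1$. Using \eqref{eq:twothirds}, we obtain
\[
\sum_eg(e)\ge\frac34\sum_{xy}b(xy)c(xy)(\mu_x^2+\mu_y^2)
\ge\frac12\sum_{xy}b(xy)\bigl(d(x)\mu_x^2+d(y)\mu_y^2\bigr)=\sum_vd(v)Q_v .
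\]
By divisibility, $\sum_eg(e)=\sum_ef(e)+\sum_vd(v)Q_v$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $4\alpha+3\beta<1$ and $\eta>0$. There is $\xi>0$ such that, for large $n$, every $(\alpha,\beta)$-complex of order $n$ with all imbalances at most $\xi n$ contains edge-disjoint allowed triangles covering all but at most $\eta n$ edges at each vertex.
\end{lemma}

\begin{proof}
Pair the units of excess outdegree with the units of excess indegree. For each of the at most $3\xi n^2$ pairs, delete a directed path of length $2$, $3$ or $4$ from the first vertex to the second. We choose the paths greedily, using as interior vertices only those that have been so used fewer than $\sqrt\xi n$ times. This is possible because at most $9\sqrt\xi n$ vertices are excluded, each vertex loses $O(\sqrt\xi n)$ edges, and $2\alpha<\frac12$. The resulting complex is divisible.

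Let $t=\lfloor n^{1/3}\rfloor$. We apply Lemma \ref{lem:frac} $t$ times, and after each application we forbid all triangles that received weight more than $1/t$. At most $t^2$ further triangles on any edge become forbidden, so the lemma remains applicable if $\xi$ is small. The average $w$ of these fractional decompositions has all weights at most $2/t$.

Select each allowed triangle $T$ independently with probability $tw(T)/2$. With high probability every edge lies in $(1+o(1))t/2$ selected triangles. Apply Theorem \ref{th:egj} to the hypergraph whose vertices are the edges of the complex and whose edges are the selected triangles, with $E_v$ the set of selected triangles at $v$. The matching obtained covers all but $o(n)$ of the undeleted edges at each vertex.
\end{proof}

\subsection*{Step II: Obstructed complexes}

In this step and in Section 4, the \emph{size} of a set $S$ of vertices is $\sz S=|S|/n$, and the size of a matching is scaled in the same way. We put $m_S(v)=\sz{M(v)\cap S}$.

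\begin{lemma}\label{lem:structure}
Suppose that $4\alpha+3\beta<1$ and $\alpha+\beta<\frac3{10}$. In an obstructed $(\alpha,\beta)$-complex, the parts can be partitioned into classes $X_i$, $Y_i$, $Z_i$, where $i\in\ZZ_2^2$, so that every triangle in $X_i\times Y_j\times Z_{i+j}$ is forbidden, and any two classes in the same part have total size at most $2(\alpha+\beta)$.
\end{lemma}

\begin{proof}
Decreasing $\alpha$ if necessary, we assume that $\alpha n$ is an integer. Put
\[
\gamma=\alpha+\beta,\qquad \tau=1-3\alpha-2\beta,\qquad \eps=4\gamma-1 .
\]
The hypotheses give $\tau>\gamma$, $3\gamma<1-\alpha$, $\eps<\frac15$ and $7\alpha+6\beta<2$.

The quotient of the group of balanced vectors by the span of the allowed triangles is non-trivial, so it maps onto $\ZZ_q$ for some prime $q$. The balanced vectors form a direct summand of $\ZZ^{E(G)}$, being the kernel of a map to a free abelian group. Hence there is $f:E(G)\to\ZZ_q$ whose sum vanishes on all allowed triangles but not on all balanced vectors.

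For an edge $e$ directed from $u$ to $v$, write $f(u,v)=f(e)$ and $f(v,u)=-f(e)$. To \emph{switch} at $u$ is to add a constant to all values $f(u,v)$; this does not change the sum on any balanced vector. A triangle is \emph{bad} if its sum is non-zero. Let $O(uv)$ be the set of vertices forming a bad triangle with the edge $uv$, so that $\sz{O(uv)}\le\beta$. The three parts play symmetric roles in what follows.

For $x,x'\in X$, define $h(v)=f(x,v)-f(x',v)$ on $N(x)\cap N(x')$. If $y\in Y$ and $z\in Z$ lie in this set and are adjacent, then the sums on $xyz$ and $x'yz$ differ by $h(y)-h(z)$. Thus
\begin{equation}\label{eq:cross}
h(y)\ne h(z)\quad\text{implies}\quad z\in M(y)\cup O(xy)\cup O(x'y).
\end{equation}
So for each $y$, the vertices $z$ with $h(z)\ne h(y)$ form a set of size at most $\alpha+2\beta$, and those with $h(z)=h(y)$ form a set of size at least $\tau$. In particular $h$ takes the same values on $Y$ as on $Z$. It cannot take three values, since summing over three corresponding vertices $y$ would give $2(1-2\alpha)\le3(\alpha+2\beta)$.

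We call $x$ and $x'$ \emph{similar} if $h$ is constant. Otherwise we call the two level sets of $h$ the \emph{sides} of $x,x'$. Each side meets each of $Y$ and $Z$ in a set of size between $\tau$ and $\alpha+2\beta$.

As $\tau>\alpha$, both sides contain neighbours of any third vertex of $X$. It follows that similarity is an equivalence relation, and we call its equivalence classes simply \emph{classes}. Any three vertices of a class have a common neighbour, so after switching we may assume that $h=0$ for all similar pairs. Then $f(u,v)$ depends only on the classes of $u$ and $v$. Indeed, let $xz$ and $x'z'$ be edges between the same two classes. Since $4\alpha+2\beta<1$, there is $y$ such that $xyz$ and $x'yz'$ are both allowed, and so $f(x,z)=f(x',z')$. We may therefore also speak of bad triples of pairwise adjacent classes.

If $x,x'$ are dissimilar, then two vertices of one part lying on different sides are dissimilar too. If no pair were dissimilar, then $f$ would be constant on each of the three bipartite graphs, with the constants summing to zero, and would vanish on all balanced vectors. So every part has at least two classes. Adding the sizes of two sides gives $1-2\alpha\le2(\alpha+2\beta)$. Hence $\tau>\gamma\ge\frac14$.

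\begin{claim}\label{cl:four}
Two classes in the same part have total size at most $2\gamma$. Consequently every part has at least four classes.
\end{claim}

We first show that every edge $vw$ lies in a bad triangle. The sides of $w$ and a vertex dissimilar to $w$ show that $w$ has a neighbour $v'$, in the part of $v$, which is dissimilar to $v$. Since $\tau>\gamma$, the side of $v,v'$ not containing $w$ has a vertex of the third part outside $M(w)\cup O(v'w)$. By \eqref{eq:cross} this vertex lies in $O(vw)$.

Let $W,W'\subseteq Z$ be distinct classes. Call $xy$ a \emph{$W$-edge} if $O(xy)$ meets $W$. In that case $O(xy)$ contains all common neighbours of $x$ and $y$ in $W$, so
\begin{equation}\label{eq:Wedge}
\sz W\le\beta+m_W(x)+m_W(y).
\end{equation}
Every vertex with a neighbour in $W$ lies on a $W$-edge. Starting with a $W$-edge, walk from $X$ to $Y$ along $W$-edges and from $Y$ to $X$ along $W'$-edges. If we get stuck, say at $y$ after the edge $xy$, then $W'\subseteq M(y)$, and \eqref{eq:Wedge} gives $\sz W+\sz{W'}\le\beta+2\alpha$. Otherwise we find an alternating closed walk. Averaging \eqref{eq:Wedge} along it and using $m_W(v)+m_{W'}(v)\le\alpha$ gives the bound $2\gamma$. The second assertion follows because $3\gamma<1$.

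\begin{claim}
We have $q=2$.
\end{claim}

Suppose that $q$ is odd. Let $x_1,\dots,x_4\in X$ be pairwise dissimilar, and put $h_{ij}(v)=f(x_i,v)-f(x_j,v)$. The \emph{pattern} of a common neighbour $v$ of $x_1,x_2,x_3$ is $(h_{12}(v),h_{23}(v),h_{31}(v))$. Each coordinate takes exactly two values, both of which occur in $Y$. The coordinates sum to zero, so distinct patterns differ in at least two coordinates.

Suppose that two patterns differ in all three coordinates. Then there are no other patterns, and we can choose $y,y'\in Y$ with these two patterns. Let $z\in Z$ be adjacent to $y$ and $y'$. If $z$ is adjacent to all of $x_1,x_2,x_3$, then the three triangles $x_iyz$, or the three triangles $x_iy'z$, have distinct sums, so two of them are bad. If $z$ is adjacent to exactly two of $x_1,x_2,x_3$, then \eqref{eq:cross} gives one bad triangle of this form. Hence $Z$ is covered twice by the six sets $O(x_iy)$, $O(x_iy')$, the three sets $M(x_i)$, and two copies each of $M(y)$ and $M(y')$. This gives $2\le6\beta+7\alpha$, which is false.

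Therefore any two patterns differ in exactly two coordinates, and there are at least three patterns. Three of them can be written as $c+(a_1,0,0)$, $c+(0,a_2,0)$ and $c+(0,0,a_3)$ with $a_i\neq0$. All have sum zero, so $a_1=a_2=a_3=:a$. The only other candidate is $c+(a,a,a)$, and its sum is $2a\ne0$.

The same applies to any three of the four vertices. Thus the two values of each $h_{ij}$ differ by $\pm a$. Let $S_{ij}\subseteq Z$ be the set where $h_{ij}$ equals its other value plus $a$. Then $S_{ij}$ and $S_{ji}$ are the two sides of $x_i,x_j$ in $Z$. The number of sets among $S_{ij},S_{jk},S_{ki}$ containing a common neighbour of $x_i,x_j,x_k$ in $Z$ is either always $1$ or always $2$.

Take $z\in Z$ adjacent to all four vertices. The relation $z\in S_{ji}$ defines a tournament with no cyclic triangle, so we may assume that $z\in S_{ji}$ whenever $i<j$. Then $S_{ij},S_{jk},S_{ki}$ are pairwise disjoint whenever $i<j<k$. Moreover, a vertex of $S_{12}\cap S_{34}$ would lie in neither $S_{31}$ nor $S_{13}$, and a vertex of $S_{23}\cap S_{41}$ would lie in neither $S_{42}$ nor $S_{24}$. So $S_{12},S_{23},S_{34},S_{41}$ are pairwise disjoint, contradicting $\tau>\frac14$.

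\begin{claim}\label{cl:few}
The largest class in each part has size at least $\frac17$ and greater than $\alpha$.
\end{claim}

Let $x_1,\dots,x_k\in X$ be pairwise dissimilar, and put $d=1-\alpha$ and $\rho=1-2\gamma>\frac25$. For each $i$ choose exactly $dn$ neighbours of $x_i$ in each of $Y$ and $Z$. Let $s_i(v)=(-1)^{f(x_i,v)}$ on these, and $s_i(v)=0$ elsewhere. For $i\ne j$, the mean of $s_is_j$ over $Y$, or over $Z$, has absolute value at most $2(\alpha+2\beta)-(1-2\alpha)=\eps$. So $I(y,z)=\sum_is_i(y)s_i(z)$ has mean square at most $kd^2+k(k-1)\eps^2$ on $Y\times Z$.

For each $y\in Y$ choose exactly $dn$ neighbours $z\in Z$. Let $J(y,z)=(-1)^{f(y,z)}$ for these, and $J(y,z)=0$ otherwise. If $s_i(y)\ne0$, then $J(y,z)s_i(y)s_i(z)$ has mean at least $1-2\alpha-2\beta=\rho$ over $z$. Thus $IJ$ has mean at least $kd\rho$, and the Cauchy--Schwarz inequality yields
\[
kd\rho^2\le d^2+(k-1)\eps^2 .
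\]
For $k=8$ this gives $d(1.28-d)<0.28$, which is false for $\frac34\le d\le1$. For $k\alpha\ge1$ it gives $\rho^2-\eps^2\le\alpha d$, whereas $\rho^2-\eps^2=4\gamma(1-3\gamma)>\alpha$. So the number $k$ of classes satisfies $k\le7$ and $k\alpha<1$, which proves the claim.

\medskip
Now let $W$ be a class with $\sz W>\alpha$, say $W\subseteq Y$. Every vertex of $X\cup Z$ has a neighbour in $W$. Let $D$ be the graph of those edges between $X$ and $Z$ whose classes form a bad triple with $W$. If we switch whole classes so that $f=0$ on all edges meeting $W$, then $D$ consists of the edges $xz$ with $f(x,z)=1$.

For $w\in W\cap N(x)$, the neighbourhood $D(x)$ lies in $O(xw)\cup M(w)$, so $\sz{D(x)}\le\gamma$. If $x,x'$ are dissimilar, then one of their sides in $Z$ lies in $D(x)\triangle D(x')$. Since $\tau>\gamma$, we get
\begin{equation}\label{eq:private}
\sz{D(x)\triangle D(x')}\ge\tau\qquad\text{and}\qquad \bigl(D(x)\setminus D(x')\bigr)\cap N(x')\ne\emptyset .
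\end{equation}
In particular no $D(v)$ is empty. Call $v$ \emph{mixed} if $D(v)$ meets more than one class, and call $W$ \emph{pure} if no vertex is mixed.

Suppose that $W$ is pure. By \eqref{eq:private}, dissimilar vertices of $X$ have their $D$-neighbourhoods in different classes, and the same holds for $Z$. So $D$ matches the classes of $X$ bijectively with those of $Z$. By \eqref{eq:private} again, every vertex of either of these parts has a neighbour in every class of the other.

\begin{claim}\label{cl:pure}
A class $W$ with $\sz W>\alpha$ is pure if $\sz W>\eps$, or if no class in any part is larger than $W$.
\end{claim}

Let $p=\sz W$. Suppose that $xz\in D$ and that $z$ is mixed. Choose $x'\in D(z)$ dissimilar to $x$, and then a neighbour $z'$ of $x'$ in $D(x)\setminus D(x')$. The vertices $z,z'$ are dissimilar, so $x$ is mixed too. Thus the sets $X'\subseteq X$ and $Z'\subseteq Z$ of mixed vertices form a union of components of $D$.

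Exactly three edges of the cycle $xzx'z'$ lie in $D$. Hence $Y$ is covered by the four sets $M(\cdot)\cap Y$ of its vertices and the four sets $O(\cdot)$ of its edges. The sizes of these eight sets add up to at most $1+\eps$. A vertex of $W$ lies in one of $M(x),M(z'),O(xz')$, and also in one of $M(z),M(x'),O(x'z)$. If it is adjacent to $x$ and $z$, then it lies in $O(xz)$ as well. Therefore
\begin{equation}\label{eq:excess}
p\le\eps\qquad\text{and}\qquad m_W(x)+m_W(z)\ge2p-\eps .
\end{equation}
This settles the case $p>\eps$.

Assume now that $W$ is a largest class, so that $p\ge\frac17$. The mean of $m_W$ over $X$, and over $Z$, is at most $\alpha p$. By \eqref{eq:excess}, a matching in $D[X'\cup Z']$ has size at most
\[
\frac{2\alpha p}{2p-\eps}\le\frac{2\alpha}{2-7\eps}<\frac13 .\]
The last inequality is equivalent to $6(4\alpha+3\beta)+10\gamma<9$. By K\H{o}nig's theorem, $D[X'\cup Z']$ has a vertex cover $C$ with $\sz C<\frac13$.

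By \eqref{eq:private}, the $D$-neighbourhoods of three pairwise dissimilar vertices in one part have a union of size at least $3\tau/2>\frac13$. The vertices $z$, $z'$ and a neighbour of $x$ in $D(x')\setminus D(x)$ are three such vertices. So $\sz{X'}\ge3\tau/2$, and symmetrically $\sz{Z'}\ge3\tau/2$. It also follows that each of $X'\setminus C$ and $Z'\setminus C$ meets at most two classes.

If one of them meets two classes, then $\sz C\ge(3\tau/2-2p)+\tau$. Otherwise $\sz C\ge3\tau-2p$. In both cases
\[
\sz C\ge\tfrac52\tau-2\eps>2-\tfrac{11}2\gamma>0.35,
\]
a contradiction. This proves the claim.

\medskip
We can now determine the bad triples. By symmetry, assume that a largest class is $Y_0\subseteq Y$. It is pure by Claims \ref{cl:few} and \ref{cl:pure}. We switch as above, and index the classes $X_0,\dots,X_r$ and $Z_0,\dots,Z_r$ so that $Z_0$ is largest in $Z$ and $f=1$ between $X_i$ and $Z_j$ exactly when $i=j$. By Claim \ref{cl:four}, $r\ge3$.

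Let $y\in Y\setminus Y_0$ have a neighbour $x\in X_i$. Comparing $y$ with a vertex of $Y_0$, we see that the vertices $z$ with $f(y,z)\ne f(y,x)$ form a set of size at least $\tau>\gamma$. One of them lies outside $M(x)\cup O(xy)$. It satisfies $f(x,z)=1$, and so it belongs to $Z_i$. By symmetry, $y$ has a neighbour in $X_i$ if and only if it has one in $Z_i$, and $f(y,\cdot)$ then takes different values on these two classes. We divide the indices $i$ for which this happens into two \emph{groups}, according to the value of $f(y,\cdot)$ on $X_i$. A triangle $xyz$ with $x\in X_i$ and $z\in Z_j$ is then bad precisely when $i$ and $j$ are distinct members of the same group.

For one of the groups, the neighbours of $y$ in the corresponding classes of $Z$ form a set $S$ with $\sz S\ge(1-\alpha)/2>3\gamma/2$. Suppose that this group has three distinct indices, and take neighbours $x$ of $y$ in the three corresponding classes of $X$. The three sets $O(xy)\cup M(x)$ cover $S$ twice, which is impossible. So $\sz{Z_0}>3\gamma/4>\eps$, and $Z_0$ is pure by Claims \ref{cl:few} and \ref{cl:pure}.

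Consequently every vertex of $X$ or $Y$ has a neighbour in each class of the other of these parts. Moreover we can list the classes of $Y$ as $Y_0,\dots,Y_r$ so that $(X_i,Y_j,Z_0)$ is bad exactly when $i=j$. For $j\ne0$, the groups of a vertex of $Y_j$ are then $\{0,j\}$ and its complement. Hence
\begin{equation}\label{eq:badtriples}
\begin{gathered}
(X_i,Y_j,Z_l)\text{ is bad if and only if one index is $0$ and the other two are equal,}\\
\text{or the three indices are distinct and non-zero.}
\end{gathered}
\end{equation}

Suppose that $r\ge4$. Let $xy$ be an edge between $X_i$ and $Y_j$, where $i,j\ne0$, and put $m=m_{Z_0}(x)+m_{Z_0}(y)$. By \eqref{eq:badtriples},
\[
\sz{Z_0}\le\beta+m\quad\text{if }i=j,\qquad\qquad
1-\sz{Z_0}-\sz{Z_i}-\sz{Z_j}\le\beta+2\alpha-m\quad\text{if }i\ne j .
\]
There is a closed walk that alternates between these two kinds of edges. Averaging along it, we find $l\ne0$ with $\sz{Z_l}\ge\frac12-\gamma>\max\{\alpha,\eps\}$. So $Z_l$ is pure. However, for $j\notin\{0,l\}$ the triple $(X_i,Y_j,Z_l)$ is bad for $r-2\ge2$ values of $i$, a contradiction.

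Thus $r=3$. When the indices are identified with $\ZZ_2^2$, the condition in \eqref{eq:badtriples} reads $i+j+l=0$. Bad triangles are forbidden, and Claim \ref{cl:four} gives the bound on the sizes.
\end{proof}

\begin{lemma}\label{lem:klein}
In the situation of Lemma \ref{lem:structure}, let the largest class have size $\frac14+\delta$. Then $0\le\delta<\frac14$ and
\[
4\delta(1-4\alpha-3\beta)\le\Bigl(\beta+\frac\alpha2-\frac14\Bigr)(1-4\delta).
\]
In particular, $2\alpha+4\beta\ge1$.
\end{lemma}

\begin{proof}
Put $p=\frac14+\delta$ and $\gamma=\alpha+\beta$. The bound on pairs of classes shows that every class has size at least $1-3\gamma>\alpha$, and that $\frac14\le p\le3\gamma-\frac12<\frac12$. For $x\in X_i$, $y\in Y_j$ and $l=i+j$, let
\[
s(x,y)=m_{Z_l}(x)+m_{Z_l}(y)+\beta-\sz{Z_l}.
\]
Then $s(x,y)\ge\beta-p$ always, and
\begin{equation}\label{eq:slack}
s(x,y)\ge\sz{M(x)\cap M(y)\cap Z_l}\ge0\quad\text{if $xy$ is an edge.}
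\end{equation}
If $s_{ij}$ denotes the mean of $s$ on $X_i\times Y_j$, then
\begin{equation}\label{eq:slacksum}
\sum_{i,j}s_{ij}\le8\alpha+16\beta-4 .
\end{equation}

Suppose that $p\le2\alpha$. Then $\alpha\ge\frac18$, and so $\beta<p$. Since all classes have size more than $\alpha$, the densities of non-edges in the sixteen pairs $(X_i,Y_j)$ add up to at most $4$. Hence $4(\beta-p)\le8\alpha+16\beta-4$. This gives $1\le2\alpha+3\beta+p\le4\alpha+3\beta$, a contradiction.

So $p>2\alpha$. By symmetry, let $Z_l$ be a largest class. A vertex cover of $G[X_i\cup Y_j]$ either contains one of the two classes, or omits a set of size at most $\alpha$ from each. In both cases its size is at least $\sz{X_i}+\sz{Y_j}-p$. By K\H{o}nig's theorem, the four graphs with $i+j=l$ together contain a matching of size at least $2-4p$. Summing \eqref{eq:slack} over this matching gives $(p-\beta)(2-4p)\le2\alpha p$, that is,
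\[
\delta(2-4p-4\alpha)\le\Bigl(\beta+\frac\alpha2-\frac14\Bigr)(1-4\delta).
\]
Finally, $2-4p-4\alpha\ge4(1-4\alpha-3\beta)$ because $p\le3\gamma-\frac12$.
\end{proof}

\subsection*{Step III: Absorbers}

In the last two steps we fix $\alpha'>\alpha$ and $\beta'>\beta$ such that
\begin{equation}\label{eq:hyp}
4\alpha'+3\beta'<1\quad\text{and no $(\alpha',\beta')$-complex is obstructed.}
\end{equation}
We also fix $\sigma>0$ with $\alpha+4\sigma\le\alpha'$ and $\beta+4\sigma\le\beta'$.

\begin{lemma}\label{lem:absorber}
For every $m$ there is $m'$ such that the following holds in every $(\alpha,\beta)$-complex of large order $n$. Let $W\subseteq B$ be vertex sets with at most $m$ and $\sigma n$ vertices in each part, respectively, and let $L\subseteq G[W]$ be divisible. Then there is a graph $\Gamma_L\subseteq G$ with at most $m'$ edges, no edge inside $W$ and no vertex in $B\setminus W$, such that both $\Gamma_L$ and $\Gamma_L\cup L$ have decompositions.
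\end{lemma}

\begin{proof}
Let $s$ be large in terms of $m$ and $\sigma$. Let $S$ be a random sequence of $s$ distinct vertices outside $B$ from each part. With probability at least $\frac12$, every vertex of $W\cup S$ has at most $\alpha's$ non-neighbours in each other part of $S$, and every edge of $G[W\cup S]$ forms a forbidden triangle with at most $\beta's$ vertices of $S$.

The edges and allowed triangles on $W\cup S$ can be arranged in only a bounded number of ways. Apply Theorem \ref{th:erdos} to the sequences with the above property that give the most frequent arrangement. For any constant $t$, we obtain such a sequence $S$ together with $t$ \emph{twins} outside $B$ for each of its vertices: replacing any vertices of $S$ by their twins does not change the arrangement.

We construct a signed family of allowed triangles with sum $L$. For each edge of $L$, take a positive triangle whose third vertex is a new vertex of $S$. As $L$ is divisible, the new edges at a vertex $w\in W$ can be split into pairs $wu,wu'$ with $u,u'$ in different parts. For each pair choose new vertices $v,v'\in S$ such that $wuv$, $wvv'$ and $wv'u'$ are allowed, and give these triangles the signs $-,+,-$. Each choice is made from at least $(1-3\alpha'-2\beta')s>s/4$ vertices, so new ones are available.

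The sum of the family now differs from $L$ by a balanced vector on $G[S]$. By \eqref{eq:hyp} we can cancel this vector by adding signed allowed triangles inside $S$. As there are finitely many arrangements, the number of triangles in the family can be bounded in terms of $m$ and $s$. The family has the following property: each edge of $L$ lies in just one triangle, and every other edge outside $G[S]$ that occurs lies in exactly one positive and one negative triangle.

Suppose that an edge $xy$ of $G[S]$ occurs. Then it lies in a positive triangle $xyz$ and in a negative triangle $xyz'$. If $z=z'$, delete both. Otherwise take unused twins $x',y'$ of $x,y$, and replace the two triangles by the six allowed triangles on the right of the identity
\[
xyz-xyz'=x'yz+xy'z+x'y'z'-x'y'z-x'yz'-xy'z' .
\]
This preserves the sum and the above property, and it reduces the number of incidences between triangles and edges of $G[S]$. So the process ends after a bounded number of steps, and there are enough twins if $t$ is large. At the end, the negative triangles decompose a graph $\Gamma_L$, and the positive ones decompose $\Gamma_L\cup L$.
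\end{proof}

\subsection*{Step IV: Completing the decomposition}

\begin{lemma}\label{lem:reduction}
If \eqref{eq:hyp} holds for some $\alpha'>\alpha$ and $\beta'>\beta$, then every divisible $(\alpha,\beta)$-complex of large order $n$ has a decomposition.
\end{lemma}

\begin{proof}
Choose constants from right to left so that
\[
1/n\ll1/m\ll\xi\ll\eta\ll\kappa\ll\lambda\ll\sigma .
\]
Let $n_0=n$ and $n_{i+1}=\lfloor\lambda n_i\rfloor$, and let $\ell$ be the first index with $n_\ell\le m$. We choose sets $V(G)=U_0\supseteq U_1\supseteq\dots\supseteq U_\ell$ successively at random, where $U_i$ has $n_i$ vertices in each part.

For a vertex of $U_i$, consider the proportion of each part adjacent to it. For an edge of $G[U_i]$, consider the proportions of the third part forming an allowed, or a forbidden, triangle with it. By Hoeffding's inequality we may assume that these proportions change by at most $n_i^{-1/3}$ when we pass from $U_i$ to $U_{i+1}$. So in both sets they are within $\xi/10$ of their values in $U_0$.

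Apply Lemma \ref{lem:absorber} with $W=U_\ell$ to each divisible $L\subseteq G[U_\ell]$ in turn, where $B$ consists of $U_1$ and the vertices used so far. This gives edge-disjoint graphs $\Gamma_L$ of bounded total size, with no edges inside $U_1$. Deleting them from $G$ leaves a divisible graph $G_0$.

Let $F_\ell$ be empty. For $i=\ell-1,\dots,0$, form $R_i$ by selecting each edge of $G_0$ between $U_i\setminus U_{i+1}$ and $U_{i+1}$ independently with probability $\kappa$, and put $F_i=R_i\cup G[U_{i+1}]$. By Chernoff's bound and \eqref{eq:twothirds}, we may assume the following for all distinct $v,v'\in U_i\setminus U_{i+1}$.
\begin{enumerate}
\item[(a)] All imbalances in $F_i$ are at most $\xi n_i$, and all degrees in $R_i$ are at most $4\kappa n_i$.
\item[(b)] $|R_i(v)\cap R_i(v')|\le3\kappa^2n_{i+1}$. If $vv'$ is an edge, then at least $\kappa^2n_{i+1}/3$ vertices of this set form an allowed triangle with it.
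\item[(c)] $R_i(v)$ has at least $\kappa n_{i+1}/2$ vertices in each of the two parts not containing $v$. If $z\in N(v)\cap U_{i+1}$, then a proportion at least $0.65$ of the vertices $y$ of $R_i(v)$ in the third part are such that $vyz$ is allowed and $yz\notin F_{i+1}$.
\end{enumerate}

By removing allowed triangles from $G_0$, we shall obtain divisible graphs $G_1,\dots,G_\ell$ such that $F_i\subseteq G_i\subseteq G[U_i]$ and $G[U_i]-G_i$ has maximum degree at most $\sigma n_i$. This suffices, because $G_\ell\cup\Gamma_{G_\ell}$ and all the other graphs $\Gamma_L$ have decompositions.

Suppose that we have $G_i$. Then $G_i-F_i$ is an $(\alpha',\beta')$-complex on $U_i$ with imbalances at most $\xi n_i$. By Lemma \ref{lem:approx} we can remove triangles from it so as to leave a graph $H$ of maximum degree at most $\eta n_i$. We then greedily cover each edge of $H$ with both ends outside $U_{i+1}$ by an allowed triangle having two edges in $R_i$. This is possible by (b), since at most $2\eta n_i$ choices are blocked.

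Every uncovered edge at a vertex $v\in U_i\setminus U_{i+1}$ now ends in $U_{i+1}$. The set $N_v$ of these ends differs from $R_i(v)$ in at most $\eta n_i$ vertices. By divisibility it has the same number $s_v\ge\kappa n_{i+1}/3$ of vertices in each of two parts. Let $J_v$ be the bipartite graph on $N_v$ formed by the edges $yz\notin F_{i+1}$ for which $vyz$ is allowed. By (a)--(c), the graph $J_v$ has minimum degree at least $0.6s_v$, every vertex lies in at most $5\kappa n_i$ of the sets $N_v$, and $|N_v\cap N_{v'}|\le4\kappa^2n_{i+1}$ for $v\neq v'$.

We choose edge-disjoint perfect matchings in the graphs $J_v$, one at a time. If the earlier matchings use more than $s_v/20$ edges of $J_v$ at some vertex, then we stop. Otherwise, by Hall's theorem, the unused edges of $J_v$ contain $\lceil s_v/20\rceil$ edge-disjoint perfect matchings, and we pick one of these uniformly at random.

Fix $v$ and $z\in N_v$. Whatever the previous choices, the matching of an earlier $v'$ with $z\in N_{v'}$ uses an edge of $J_v$ at $z$ with probability at most $20|N_v\cap N_{v'}|/s_{v'}\le240\kappa$. So the number of edges of $J_v$ used at $z$ is dominated by a binomial variable with mean at most $1200\kappa^2n_i<s_v/200$. It exceeds $s_v/20$ with probability exponentially small in $n_i$. Hence with positive probability we never stop.

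Joining each $v$ to the edges of its matching covers all remaining edges outside $G[U_{i+1}]$. It uses no edge of $F_{i+1}$, and at most $5\kappa n_i\le\sigma n_{i+1}$ edges of $G[U_{i+1}]$ at any vertex. The uncovered edges form the required graph $G_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
Choose $\alpha'>\alpha$ and $\beta'>\beta$ with $4\alpha'+3\beta'<1$ and $2\alpha'+4\beta'<1$. These inequalities imply $\alpha'+\beta'<\frac3{10}$. So \eqref{eq:hyp} holds by Lemmas \ref{lem:structure} and \ref{lem:klein}, and Lemma \ref{lem:reduction} applies.
\end{proof}

\section{The boundary of the set of feasible points}

Our first construction adapts the parity obstruction of Lee \cite{Lee} to Latin squares with prescribed entries. The second is a counting argument of the kind used in \cite{Wanless}.

\begin{lemma}\label{lem:examples}
The point $(\frac1k,\frac14-\frac1{2k})$ is tight for every integer $k\ge3$, and so is $(\frac18,\frac16)$.
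\end{lemma}

\begin{proof}
Let $n=4km$. Give every row, column and symbol a label in $\ZZ_2^2$ and a colour in $\{1,\dots,k\}$, using each combination $m$ times in each part. Call a triple (row, column, symbol) \emph{special} if its labels sum to zero. If the sum of the labels is $(u,v)$, then the indicator of being special equals $(1+u)(1+v)$ modulo $2$. This expands into terms that each depend on at most two members of the triple. A Latin square uses every pair exactly once, so its number of special entries has the same parity for all Latin squares. The Cayley table of $\ZZ_2^2\times\ZZ_{km}$ has $n^2$ special entries, so this number is always even.

For every colour and every triple of labels with sum zero, let $P$ contain a Latin square of order $m$ on the corresponding rows, columns and symbols. Add to $P$ one special entry with three different colours. Let $A$ consist of all other special triples with three different colours. Then $P$ is a $(\frac1k+\frac1n)$-dense PLS that avoids $A$, and every pair lies in at most $(k-2)m=(\frac14-\frac1{2k})n$ triples of $A$. A special triple with a repeated colour contains a pair already used by $P$. So a completion avoiding $A$ would have exactly $16km^2+1$ special entries, which is impossible.

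For the second point, let $n=6m$ with $m\ge5$ odd. Use six colours, each $m$ times in each part, and divide them into two palettes of three. Give a pair weight $4$ if its colours agree, weight $-2$ if they are different colours of one palette, and weight $1$ otherwise. The weight of a triple is the sum over its three pairs, so the entries of any Latin square have total weight $9mn$.

The only triples of negative weight are those with three different colours from one palette. Let $A$ consist of these; it is an $(m,m,m)$-array. For each colour, let $P$ contain $t=\lfloor3m/4\rfloor+1$ disjoint transversals of a cyclic Latin square on the rows, columns and symbols of that colour. Then $P$ is $(\frac18+\frac1n)$-dense and avoids $A$. Its weight is $12tn>9mn$, so every completion contains a triple of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tight}]
The point $(\frac14,0)$ is tight by \cite{Wanless}, and a limit of tight points is tight. In view of Lemma \ref{lem:examples}, it remains to consider a tight point with $0<\alpha<\frac1{10}$ and $\beta=\frac14-\frac\alpha2$, and to show that $1/\alpha$ is an integer.

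By Lemma \ref{lem:reduction}, there is an obstructed $(\alpha+\eta,\beta+\eta)$-complex for every small $\eta>0$. Below, $o(1)$ refers to $\eta\to0$. Lemma \ref{lem:structure} applies to these complexes, and by Lemma \ref{lem:klein} all classes have size $\frac14+o(1)$. In particular, a vertex is non-adjacent to at most $\frac25$ of any class in another part. We use the function $s$ from the proof of Lemma \ref{lem:klein}, with parameters $\alpha+\eta$ and $\beta+\eta$.

Give every edge between $X_i$ and $Y_j$ mass $1/(5|X_i||Y_j|)$. This can be increased to a probability distribution on these edges with uniform marginals. Indeed, the mass still to be placed is at least $\frac45$, while two non-empty subsets of $X_i$ and $Y_j$ with no edge between them require at most $\frac25$ each; so the weighted form of Hall's theorem applies. As $s$ is a function of $x$ plus a function of $y$ on $X_i\times Y_j$, its expectation under this distribution is $s_{ij}$. The right side of \eqref{eq:slacksum} is $24\eta$. By \eqref{eq:slack}, the mean of $s$ over the edges between $X_i$ and $Y_j$ is therefore $o(1)$. The same holds for the other pairs of parts.

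Now restrict to $X_0,Y_0,Z_0$, each with its uniform probability measure. Let $M_{XY}$ be the $0/1$ kernel of non-adjacency on $X_0\times Y_0$, and define $M_{YX},M_{XZ},\dots$ likewise. Since $s$ has mean $o(1)$, for almost all edges $xy$ the degrees of $x$ in $M_{XZ}$ and of $y$ in $M_{YZ}$ add up to $2\alpha+o(1)$. Any two vertices of one class are both adjacent to at least a fifth of another class. So each kernel is regular, up to an error $o(1)$ in mean. The three densities have pairwise sums $2\alpha+o(1)$, and hence each is $\alpha+o(1)$.

The product $M_{XZ}M_{ZY}$ thus has mean $\alpha^2+o(1)$, and is at most $\alpha+o(1)$ on almost all pairs. By \eqref{eq:slack}, all but $o(1)$ of its mass lies on the support of $M_{XY}$, which has measure $\alpha+o(1)$. Therefore $M_{XZ}M_{ZY}\approx\alpha M_{XY}$, where $\approx$ denotes an error $o(1)$ in the Hilbert--Schmidt norm. This holds for every ordering of the parts, and so
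\[
M_{XY}M_{YX}M_{XY}\approx\alpha^{-1}M_{XY}M_{YX}M_{XZ}M_{ZY}\approx M_{XY}M_{YZ}M_{ZY}\approx\alpha^2M_{XY}.
\]
The singular values $\theta$ of $M_{XY}/\alpha$ consequently satisfy
\[
\sum\theta^2=\frac1\alpha+o(1)\qquad\text{and}\qquad\sum\theta^2(\theta^2-1)^2=o(1).
\]
By the second equation, the values $\theta\le\frac12$ contribute $o(1)$ to the first sum, and each of the boundedly many others is $1+o(1)$. Hence $1/\alpha$ is an integer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
By Theorem \ref{th:tight}, for small $\eta>0$ the point $(\alpha+\eta,\frac14-\frac\alpha2+\eta)$ is feasible when $\alpha=\frac2{23}$ and when $\alpha=\frac2{21}$, but not when $\alpha=\frac1{11}$. The third point lies on the segment between the first two.
\end{proof}

\section{Concluding Remarks}

The parity argument in Lemma \ref{lem:examples} also works with no prescribed entries. Change the label of one row from $(0,0)$ to $(1,0)$, and that of one column from $(0,0)$ to $(0,1)$. The Cayley table then has $(n-1)^2$ special entries, an odd number, so every Latin square has a special entry. The special triples thus form an unavoidable $(\frac n4+1,\frac n4+1,\frac n4+1)$-array. Hence the threshold on the $\beta$-axis is $\frac14$, rather than the value $\frac13$ suggested in \cite{Haggkvist}.

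We have not determined the boundary of the feasible set between the tight points. For $0<\alpha\le\frac1{10}$ the gap is small. All $\beta<\frac14-\frac\alpha2$ are feasible by Theorem \ref{th:main}, and Lemma \ref{lem:examples} with $k=\lfloor1/\alpha\rfloor+1$ shows that no $\beta>\frac14-\frac\alpha2+\frac{\alpha^2}2$ is. Less is known for $\frac18<\alpha<\frac14$. For instance, our results place the answer to the following question between $\frac17$ and $\frac16$.

\begin{problem}
What is the supremum of the numbers $\alpha$ for which $(\alpha,\alpha)$ is feasible?
\end{problem}

Finally, our proof needs $n$ to be very large. It does not show for which points the conclusion of Theorem \ref{th:main} holds for every order.

\end{document}
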